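# Lehmer's problem for normal functions and algebraic cycles in Lefschetz pencils

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound from below the height of a multivalued normal function by a small negative power of the gonality of its field of definition. The variation of Hodge structure may have any level. It is assumed to have big monodromy and degenerations of semi-abelian type. In particular, Lehmer's inequality holds, with a power saving, for algebraic cycles on every Lefschetz pencil of hypersurfaces of odd dimension at least 3 and degree at least 3.

**Contents**

§1. Heights of normal functions

§2. Small values of normal functions

§3. Gonality and monodromy

§4. Proofs of the main results

§5. Examples and complements

## Introduction

Let $A$ be an abelian variety of dimension $g$ over a number field, or over a function field and without isotrivial factor. Lehmer's problem asks whether every non-torsion point of degree $D$ has canonical height at least $c/D$. For simple $A$, the conjecture of David and Hindry [DH00], stated over number fields, predicts $cD^{-1/g}$.

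The same question makes sense for the Beilinson height [Bei87] of a homologically trivial cycle. Over the function field of a complex curve, this height depends only on the normal function of the cycle. We prove Lehmer's inequality in this setting under two conditions on the monodromy. Our bound has the form
$$
\hat h(\nu)\ \ge\ c\,\operatorname{gon}(C)^{-\kappa},
$$
where $C$ is a curve over which the normal function $\nu$ is defined, and $\kappa=O(1/g)$ for variations of rank $2g$ and fixed level (Theorem 1.2.2). The gonality is at most a constant times the degree, and may be much smaller. For a Lefschetz pencil of quintic threefolds one can take $\kappa=1/27$.

The earlier work closest to ours concerns abelian varieties. Over number fields, Masser [Ma86] obtained a general bound whose exponent grows with $g$, and [DH00] treats complex multiplication up to logarithms. Over function fields, the exponent 2 is known for elliptic curves ([HS90], [Si24]), and conditionally for certain abelian surfaces [LS21]. Looper–Yap [LY26] and Gao–Gu [GG26] prove inequalities of Lang–Silverman type over function fields. Their results are uniform in the abelian variety, whereas we fix the family and vary the field. We know of no earlier Lehmer inequality for degenerating families of non-algebraic intermediate Jacobians.

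We do not reach the exponent $1/g$, and we do not treat arbitrary monodromy. See 5.2.

The proof compares two facts about the values of $\nu$ in a fibre.

First, if the height is small, few of these values are close to zero. Theta functions are not available here, and the bundle $H_{\mathcal O}/F^0$ is not seminegative in general. We construct a function which is subharmonic along horizontal sections, and continue it through the degenerate fibres.

Second, if the gonality is also small, most of the values are close to torsion points of small order. The two facts are incompatible for the multiples of $\nu$.

Several ingredients come from elsewhere. The alternative between spreading out and lying near torsion points is in the spirit of [BFLM11]. Negative powers of a norm are used as in [EM04]. Gonality enters through Hersch's balancing [He70], as in [LiY82], and through the circle separators of [MTTV97]. The short words for unipotent matrices are of the kind used in [LMR00].

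The results are stated in §1. The first fact is proved in §2. In §3 we prepare the second, and in §4 we complete the proofs. Examples are in §5.

## §1. Heights of normal functions

### §1.1. The height

**1.1.1.** Let $B$ be a smooth connected complex algebraic curve with smooth completion $\bar B$. Let $H$ be a polarized integral variation of Hodge structure on $B$, of weight $-1$ and rank $2g$. Its *level* $k$ is the largest $|p-q|$ with $h^{p,q}\ne0$.

We write $H^p=H^{p,-1-p}$. Thus $p$ takes $k+1$ values, the smallest being $p_0=-(k+1)/2$. The Hodge metric is denoted by $(\ ,\ )$ and $|\ |$.

**1.1.2.** Let $\pi:C\to\bar B$ be a finite morphism of degree $D$ from a smooth connected projective curve, and put $C^\circ=\pi^{-1}(B)$. A *normal function on $C$* is a holomorphic horizontal section $\nu$ of $H_{\mathbf Z}\backslash H_{\mathcal O}/F^0$ over $C^\circ$.

Identify this bundle of tori with $H_{\mathbf R}/H_{\mathbf Z}$, and let $s$ be a local real lift of $\nu$. Holomorphy says that $\nabla^{0,1}s$ has values in $F^0$. Horizontality says that $\nabla^{1,0}s$ has values in $F^{-1}$. As $s$ is real, the two conditions together mean that
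$$
\alpha:=\nabla^{1,0}s\quad\text{has values in }H^{-1}.
$$
The form $\alpha$ does not depend on the lift. We define
$$
\hat h(\nu)=\frac1D\int_{C^\circ}|\alpha|^2 .
$$
The integral is conformally invariant. The number $\hat h(\nu)$ is unchanged by pull-back to a cover of $C$, and $\hat h(n\nu)=n^2\hat h(\nu)$.

**1.1.3.** Up to a normalizing factor, the integrand is the Betti form of $\nu$ (cf. [GZ24]). For an abelian scheme, $\hat h$ is therefore the Néron–Tate height ([CGHX21], [CDMZ19]). For the normal function of a cycle, the integral is the self-intersection of its class in the parabolic cohomology of $C^\circ$, by [Z79]. So $\hat h$ is the geometric Beilinson height, up to sign and normalization. The proofs use only the definition in 1.1.2.

### §1.2. Main results

**1.2.1.** We consider two conditions on $H$.

(1) The monodromy group $\Gamma$ has finite index in $\operatorname{Sp}(H_{\mathbf Z})$.

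(2) At each point of $\bar B\smallsetminus B$, the logarithm $N$ of the unipotent part of the local monodromy satisfies $N^2=0$, and $\operatorname{Im}N$ is of type $(-1,-1)$ in the limit mixed Hodge structure.

Condition (2) holds for all abelian schemes and for all nodal degenerations. Put
$$
c_k=\cos\frac{\pi}{k+2},\qquad a_k=2+\frac1{1-c_k}.
$$
Then $a_1=4$, $a_3=5+\sqrt5$, and $a_k\le 2+(k+2)^2/4$.

**Theorem 1.2.2.** *Assume $g\ge3$ and that $H$ satisfies 1.2.1 (1) and (2). Let $\kappa>a_k/(2g-3)$. There is $c=c(H,\kappa)>0$ such that*
$$
\hat h(\nu)\ge c\,\operatorname{gon}(C)^{-\kappa}
$$
*for every $\pi:C\to\bar B$ and every non-torsion normal function $\nu$ on $C$.*

No condition is imposed on the ramification of $\pi$.

**Corollary 1.2.3.** *Let $X$ be the generic fibre, over $K=\mathbf C(t)$, of a Lefschetz pencil of hypersurfaces in projective space, of odd dimension $n\ge3$ and degree $e\ge3$. There are $c>0$ and $\kappa<1$ with the following property. Let $Z$ be a homologically trivial cycle of codimension $(n+1)/2$ on $X$, defined over an extension of $K$ of degree $D$. If its normal function $\nu_Z$ is not torsion, then*
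$$
\hat h(\nu_Z)\ge cD^{-\kappa}.
$$
*In particular, Lehmer's inequality $\hat h(\nu_Z)\ge c/D$ holds.*

**1.2.4.** *Reductions and notation.* We may replace $B$ by a fixed finite étale cover, and $C$ by a component of the base change. This multiplies the gonality by at most a constant. We may also enlarge the lattice. So we assume from now on that the local monodromies are unipotent, that $H_{\mathbf Z}$ has fibre $\mathbf Z^{2g}$ with a multiple of the standard form, and that $\Gamma$ contains the principal congruence subgroup $\Gamma(\ell)$.

Near a puncture we use a coordinate $q=e^{2\pi i\tau}$ and put $y=\operatorname{Im}\tau$. We extend $y$ to a smooth function $y\ge1$ on $B$. We fix a conformal metric on $B$ which equals $|d\tau|^2/y^2$ near the punctures. The Higgs field is bounded for this metric.

The derivatives $\partial$, $\bar\partial$ and $\Delta=\partial\bar\partial$ are taken in a local coordinate of $B$ which has unit length at the point considered. We write $\int^*$ for $D^{-1}\int_{C^\circ}$ with respect to the pulled-back area. Thus $\hat h(\nu)=\int^*|\alpha|^2$.

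Constants in $\lesssim$, $\asymp$ and $O(\ )$ never depend on $C$ or $\nu$.

## §2. Small values of normal functions

### §2.1. Statement

Fix a small coordinate disc $U\Subset B$, with its area normalized to be 1. Give $\pi^{-1}(U)$ the pulled-back measure $\mu$ and the probability measure $\mathbf P=\mu/D$. A flat trivialization over $U$ turns $\nu$ into a map
$$
x:\pi^{-1}(U)\to\mathbf T^{2g}=(\mathbf R/\mathbf Z)^{2g}.
$$
We write $\|\ \|$ for the distance to zero in a real torus.

**Proposition 2.1.1.** *Let $\beta>0$ satisfy $(1+\beta)c_k<1$. For every normal function $\nu\neq0$ and every $r>0$,*
$$
\mathbf P(\|x\|\le r)\lesssim r^{2\beta}+\hat h(\nu)/r^2 .
$$

Note that $\beta<1$, since $c_k\ge1/2$.

### §2.2. Two differential inequalities

**2.2.1.** In this subsection, $s$ is any local real section such that $\alpha=\nabla^{1,0}s$ has values in $H^{-1}$. Write
$$
\nabla^{1,0}=\partial+\theta,\qquad \nabla^{0,1}=\bar\partial+\theta^*,
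$$
where $\partial,\bar\partial$ form the Chern connections of the $H^p$. Flatness gives $[\partial,\bar\partial]=-[\theta,\theta^*]$ and $[\bar\partial,\theta]=[\partial,\theta^*]=0$.

For $p_0\le p\le-1$, identify $\mathcal L_p=H_{\mathcal O}/F^{p+1}$ with $\bigoplus_{j\le p}H^j$. Let $\Pi_p$ be the orthogonal projection onto this sum. The holomorphic structure of $\mathcal L_p$ is $\bar\partial+\Pi_p\theta^*$, and the $(1,0)$-part of its Chern connection is $\mathcal D=\partial-\theta$.

The section $z_p=\Pi_ps$ is holomorphic. Computing the commutator of the two operators, we get
$$
\Delta|z_p|^2=|\mathcal Dz_p|^2+|\theta^*z_p|^2+|\Pi_p\theta^*z_p|^2-2|\theta z_p|^2. \tag{1}
$$

Since $\partial s=\alpha-\theta s$, the component of $\mathcal Dz_p$ in $H^j$ is $-2\theta s^{j+1}$ for $j<p$. Its component in $H^p$ is $-\theta s^{p+1}$ if $p\le-2$, and $\alpha-\theta s^0$ if $p=-1$. In particular,
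$$
|\mathcal Dz_{p-1}|\ge|\theta z_p|\qquad(p_0<p\le-1). \tag{2}
$$

Put $z=z_{-1}$. Then $|s|^2=2|z|^2$ and $|\theta s|^2=|\theta^*s|^2=|\theta z|^2+|\theta^*z|^2$. Hence
$$
\partial|s|^2=-2(\theta s,s)+O(|\alpha||s|),\qquad
\Delta|s|^2=4|\theta s|^2+O(|\alpha||\theta s|+|\alpha|^2). \tag{3}
$$

**Lemma 2.2.2.** *The function $v(s)=-(1+|s|^2)^{-\beta}$ satisfies, for some $c>0$,*
$$
\Delta v(s)\ge c\,(1+|s|^2)^{-\beta-1}|\theta s|^2-O(|\alpha|^2).
$$

*Proof.* The number $|(\theta s^p,s^{p-1})|$ is at most both $|\theta s^p||s^{p-1}|$ and $|s^p||\theta^*s^{p-1}|$. Take the geometric mean and apply the Cauchy–Schwarz inequality. This gives
$$
|(\theta s,s)|^2\le|\theta s|^2\sum_p|s^p||s^{p-1}|\le c_k|\theta s|^2|s|^2 .
$$
The last step uses that the largest eigenvalue of a path with $k+1$ vertices is $2c_k$. Now
$$
\Delta v=\beta(1+|s|^2)^{-\beta-1}\Bigl(\Delta|s|^2-(1+\beta)\frac{|\partial|s|^2|^2}{1+|s|^2}\Bigr).
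$$
By 2.2.1 (3), the last factor is at least $4(1-(1+\beta)c_k)|\theta s|^2-O(|\alpha||\theta s|+|\alpha|^2)$. $\square$

**2.2.3.** The last term of 2.2.1 (1) prevents $\log|z|$ from being subharmonic in general. We correct this by giving the quotients $z_p$ different weights. Put $m_p=2^{p-p_0}$ and
$$
\zeta=(z_p^{\otimes m_p})_p,\qquad \Phi(s)=|\zeta|^2=\sum_{p\le -1}|z_p|^{2m_p},
$$
$$
F(s)=\log\Phi+\sum_{p\le-2}\bigl(|z_p|^2+\Phi^{1/m_p}\bigr)^{1/4}.
$$
Let $\perp$ denote the component orthogonal to $\zeta$. Where $s\ne0$, put
$$
\Xi(s)=\frac1\Phi\Bigl(|(\mathcal D\zeta)^\perp|^2+\sum_p|z_p|^{2m_p-2}\bigl(|\theta z_p|^2+|\theta^*z_p|^2\bigr)\Bigr).
$$

**Lemma 2.2.4.** *There is $c_0>0$ such that $\Delta F\ge\Xi$ wherever $0<\Phi\le c_0$.*

*Proof.* Put $T_p=\Phi^{-1/m_p}|\theta z_p|^2$ and $T=\sum T_p$. Then $T_{p_0}=0$. Since $|z_p|^2\le\Phi^{1/m_p}$, we have $|z_p|^{2m_p-2}|\theta z_p|^2/\Phi\le T_p$. Applying 2.2.1 (1) to the factors of the holomorphic section $\zeta$, we obtain
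$$
\Delta\log\Phi\ge\Xi-O(T).
$$

Let $p\le-2$, $\varphi=m_p^{-1}\log\Phi$, and $\Psi=|z_p|^2+e^\varphi$. Then $e^\varphi\le\Psi\le2e^\varphi$, and
$$
|\partial\Psi|^2\le\Psi\,(|\mathcal Dz_p|^2+e^\varphi|\partial\varphi|^2).
$$
Therefore
$$
\Delta\Psi^{1/4}\ge\tfrac14\Psi^{-3/4}\bigl(\tfrac14|\mathcal Dz_p|^2-2|\theta z_p|^2+e^\varphi\Delta\varphi\bigr).
$$
Assume $\Phi\le1$. By 2.2.1 (2) and $m_{p+1}=2m_p$, the right side is at least
$$
c\,\Phi^{-1/(2m_{p+1})}\,T_{p+1}-O(T).
$$
Sum over $p$. When $\Phi$ is small, the positive terms absorb all the terms $O(T)$. $\square$

**Lemma 2.2.5.** *Consider the horizontal coordinate segments of a fixed small length which start in $\bar U$. There is $c>0$ such that $\int_I\Xi(s)\ge c$ for every such segment $I$ and every $s$ without zeros on $I$.*

*Proof.* Regard $\zeta$ as a section of the flat bundle $\bigoplus_pH^{\otimes m_p}$. The vectors $\theta\zeta$, $\theta^*\zeta$ and $(\nabla\zeta)^\perp$ all have norm $O(\Xi^{1/2}|\zeta|)$. After adjusting its phase along $I$, the unit vector $e=\zeta/|\zeta|$ therefore satisfies
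$$
|\nabla_Ie|^2+|\theta e|^2+|\theta^*e|^2\lesssim\Xi .
$$

Suppose that the lemma fails. In the limit we obtain a non-zero vector $(u_p^{\otimes m_p})_p$ which is flat along a segment $I$ and is killed there by $\theta$ and $\theta^*$. Some $u_p$ is non-zero, and we may choose it flat along $I$. It is then killed by $\theta$ and $\theta^*$ as well, so its Hodge components are flat along $I$.

Thus some non-zero flat vector lies in $F^j\cap\bar F^{-1-j}$ along $I$. By the identity theorem, it does so on the whole universal cover of $B$. The vectors with this property form a $\Gamma$-stable subspace. It is a proper subspace because the weight is odd. This contradicts the irreducibility of $\Gamma$ on $H_{\mathbf C}$. $\square$

### §2.3. Near a degenerate fibre

**2.3.1.** Fix a puncture. Take $0\le\operatorname{Re}\tau\le1$ and $y$ large. In the frame of the canonical extension, a vector with flat coordinates $s$ has coordinates $s-\tau Ns$.

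The bundles $\mathcal L_p$ extend over $q=0$. Put $W=\operatorname{Im}N$. By 1.2.1 (2), $W_{\mathbf C}$ is a subbundle of $\mathcal L_{-1}$, and it maps to zero in $\mathcal L_{-2}$ at $q=0$. Choose holomorphic frames of the extended bundles, that of $\mathcal L_{-1}$ beginning with a basis of $W$. Let $|\ |_e$ denote Euclidean norms.

By the norm estimates of [Sc73] (see also [CKS86], Theorem 5.21), a vector with coordinates $\sigma$ in the canonical extension has squared Hodge norm
$$
\asymp\ y|N\sigma|_e^2+|\sigma\bmod W|_e^2+|\sigma|_e^2/y .
$$
On $F^0$ this is $\asymp|\sigma|_e^2+y|N\sigma|_e^2$. On $F^1$ it is $\asymp|\sigma|_e^2$, because $N=O(q)$ there. By duality,
$$
|z|^2\asymp|z\bmod W|_e^2+|z|_e^2/y,\qquad |z_p|\asymp|z_p|_e\quad(p\le-2). \tag{1}
$$
We also have $y|N\alpha|_e^2\lesssim|\alpha|^2$, and non-zero lattice vectors have Hodge norm $\gtrsim y^{-1/2}$.

**2.3.2.** For small $q$, the map
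$$
(\operatorname{Ker}N)_{\mathbf R}\oplus W_{\mathbf R}\to\mathcal L_{-1},\qquad(s_0,w)\mapsto s_0+iw,
$$
is a real isomorphism. Indeed, the dimensions agree, so it suffices to prove injectivity at $q=0$. Suppose that $s_0+iw\in F^0$. Its image in the pure Hodge structure $\operatorname{Ker}N/W$ of weight $-1$ is real and lies in $F^0$, hence is zero. So $s_0+iw\in W_{\mathbf C}\cap F^0=0$.

Let $w(z)$ denote the second coordinate of $z$. It is real linear in $z$ and smooth in $q$. If $z$ is the image of a real vector $s$, then
$$
w(z)=-(y+A_q)Ns, \tag{1}
$$
where $A_q\in\operatorname{End}W_{\mathbf R}$ is smooth at $q=0$. This holds because the term $-iyNs$ contributes $-yNs$, while the contribution of $s$ vanishes on $\operatorname{Ker}N$.

For any $z$ we have $|z|_e\lesssim|z\bmod W|_e+|w(z)|_e+|w(iz)|_e$. The classes $[\alpha]$ and $[i\alpha]$ in $\mathcal L_{-1}$ are the images of the real vectors $\alpha+\bar\alpha$ and $i\alpha-i\bar\alpha$. Hence
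$$
|[\alpha]|_e\lesssim|\alpha|+y|N\alpha|_e. \tag{2}
$$
The last term is not bounded pointwise by $|\alpha|$. The next lemma bounds its integral.

For a normal function, $Ns$ is well defined modulo the lattice $NH_{\mathbf Z}$. Where it is close to zero we take its small representative. This determines $w$.

**Lemma 2.3.3.** *Fix $K_0>0$. For all large $Y$,*
$$
\int^*_{y\ge Y,\ |w|_e\le K_0}y^2|N\alpha|_e^2\ \lesssim\ Y\hat h(\nu)+1/Y .
$$

*Proof.* Put $\rho=(1+|w|_e^2)^{1/2}$. Choose a smooth non-decreasing function $\chi\le0$ with $\chi'=1$ on $[0,K_0+1]$ and $\chi=0$ on $[K_0+2,\infty)$. On $y\ge Y/2$ put
$$
f=\frac yY\,\chi\Bigl(\frac{Y\rho}{y}\Bigr).
$$
It is supported where $|Ns|_e\lesssim1/Y$, and we extend it by zero. Since $y$ is harmonic,
$$
\Delta f=\chi'\,\Delta\rho+yY\chi''\,|\partial(\rho/y)|^2 .
$$
By 2.3.2 (1), $|\partial(\rho/y)|\lesssim|N\alpha|_e+1/y$. So the second term is $O(Y|\alpha|^2+Y/y)$.

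For the first term, we have $\Delta\rho\ge\rho^{-3}|\partial w|_e^2-|\Delta w|_e$. At a given point, choose the lift $s$ with bounded flat coordinates. Then $|z|_e\lesssim y$ and $|\partial z|_e\lesssim y^{1/2}|\alpha|+y$. As $z$ is holomorphic, each term of $\Delta w(z)$ contains a derivative of $q$ or $\bar q$. Hence $|\Delta w|_e\lesssim e^{-y}(1+|\alpha|)$.

Integrate $\Delta f$ against a cutoff $\eta(y)$ which is 1 on $[Y,Y']$, vanishes outside $[Y/2,2Y']$, and has bounded Laplacian. Since $|f|\lesssim y/Y$, we have $|\int^*f\Delta\eta|\lesssim1/Y$. Letting $Y'\to\infty$, we get
$$
\int^*_{y\ge Y,\ |w|_e\le K_0}|\partial w|_e^2\lesssim Y\hat h(\nu)+1/Y .
$$
Finally, $y|N\alpha|_e\lesssim|\partial w|_e+|w|_e$ by 2.3.2 (1). $\square$

### §2.4. Proof of Proposition 2.1.1

We may assume that $\hat h(\nu)$ is finite and that $r$ is small. Put $Y=r^{-2}$. Choose a smooth non-decreasing function $\psi$ with $\psi=0$ on $[0,\infty)$ and $\psi'=1$ on $(-\infty,-1]$. Decrease $c_0$ so that $F\le-1$ where $\Phi\le c_0$. Let $\chi_1$ be a smooth cutoff which is 1 on $[0,10]$ and 0 on $[20,\infty)$.

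**2.4.1.** *The region $y\le4Y$.* For a large constant $K_1$, put
$$
u_0=\sum_s\Bigl(\psi\bigl(F(s/r)\bigr)+K_1\,\chi_1(y|s|^2)\,v(s/r)\Bigr),
$$
where $s$ runs over all lifts of $\nu$. By the bound on lattice vectors in 2.3.1, the number of non-zero terms is bounded.

Where $\Phi(s/r)\le c_0$, Lemma 2.2.4 applies to the first summand. The zeros of $\nu$ are isolated and contribute positive masses.

Where $c_0\le\Phi(s/r)\le1$, the first summand is a smooth function of the $|z_p/r|^2$. By 2.2.1, its Laplacian is $O(r^{-2}(|\theta s|^2+|\alpha|^2))$. On this set $\chi_1=1$, and Lemma 2.2.2 absorbs the term $|\theta s|^2$ when $K_1$ is large. Where $\Phi(s/r)\ge1$, the first summand vanishes.

Where $\chi_1$ varies, we have $|s|^2\asymp1/y$ and $|v(s/r)|\lesssim(r^2y)^\beta$. The cutoff therefore produces an error $O((r^2y)^\beta(1+y|\alpha|^2))$. Altogether,
$$
\Delta u_0\ \ge\sum_{s:\ \Phi(s/r)\le c_0}\Xi(s/r)\ -\ O\bigl((r^2y)^\beta+r^{-2}|\alpha|^2\bigr).
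$$
Since $\beta<1$, the error has integral $O(r^{2\beta}+\hat h(\nu)/r^2)$.

**2.4.2.** *The region $y\ge Y$.* Here Hodge balls of radius $r$ may contain many lattice points, so we use the frames of 2.3.1 instead. Put
$$
\Phi_1(s)=\sum_{p\le-2}|z_p/r|_e^{2m_p}+\bigl(|z|_e^2+r^{-2}|z\bmod W|_e^2\bigr)^{m_{-1}},
\qquad u_1=\sum_s\psi(\log\Phi_1(s)).
$$
If $\Phi_1(s)\le1$, then $s_0$ and $w$ are bounded. By 2.3.2, the flat coordinates of $s$ are then bounded. So the number of non-zero terms is again bounded.

The function $\log\Phi_1$ is subharmonic, because $\Phi_1$ is a sum of squared moduli of holomorphic functions. On $\Phi_1\le1$, differentiating the image of $s-\tau Ns$ and using 2.3.2 (2), we get
$$
|\partial z|_e\lesssim1+|\alpha|+y|N\alpha|_e,\qquad
|\partial z\bmod W|_e\lesssim|\alpha|+e^{-y},\qquad
|\partial z_p|_e\lesssim e^{-y}\quad(p\le-2).
$$
Hence, for a suitable $K_0$,
$$
\Delta u_1\ge-O\bigl(1+Y|\alpha|^2+y^2|N\alpha|_e^2\,\mathbf 1_{|w|_e\le K_0}\bigr).
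$$
By Lemma 2.3.3, the error has integral $O(r^2+\hat h(\nu)/r^2)$ over $y\ge Y$.

**2.4.3.** *Gluing.* On $Y\le y\le4Y$ we have $\Phi_1(s)\asymp\Phi(s/r)$ by 2.3.1 (1). Thus $u_0-u_1$ is bounded there, say by $K_2-1$.

Choose smooth functions $\eta_0,\eta_1$ with values in $[0,1]$ as follows. The function $\eta_0$ is 0 on $(-\infty,1]$ and 1 on $[3,\infty)$. The function $\eta_1$ is 1 on $(-\infty,2]$ and 0 on $[4,\infty)$. On the overlap put
$$
u=\max\bigl(u_0-K_2\eta_0(y/Y),\ u_1-K_2\eta_1(y/Y)\bigr).
$$
Put $u=u_0$ for $y\le Y$ and $u=u_1$ for $y\ge4Y$. The gluing adds an error of integral $O(r^2)$.

The function $u$ on $C^\circ$ is bounded above, and its Laplacian is bounded below by an integrable form. So it extends over the punctures of $C^\circ$ with non-negative point masses, and $\int^*\Delta u\le0$. We conclude that
$$
\int^*_{y\le Y}\ \sum_{s:\ \Phi(s/r)\le c_0}\Xi(s/r)\ \lesssim\ r^{2\beta}+\hat h(\nu)/r^2. \tag{1}
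$$

**2.4.4.** For almost every $P\in\pi^{-1}(U)$, lift the segment of Lemma 2.2.5 from $\pi(P)$ to a path $I_P$ starting at $P$. Let $c'>0$ be a small constant. Suppose that $\|x(P)\|\le c'r$ and $\int_{I_P}|\alpha|\le c'r$. Then a lift $s$ satisfies $\Phi(s/r)\le c_0$ all along $I_P$.

By Lemma 2.2.5 and 2.4.3 (1), these points $P$ have probability $O(r^{2\beta}+\hat h(\nu)/r^2)$. By Chebyshev's inequality, the points with $\int_{I_P}|\alpha|>c'r$ have probability $O(\hat h(\nu)/r^2)$. Replacing $r$ by $r/c'$ proves the proposition. $\square$

## §3. Gonality and monodromy

In this section, $G=\operatorname{gon}(C)$, and $\varepsilon>0$ satisfies $\hat h(\nu)\le\varepsilon^2$. We write $\mathbf E$ for expectation.

### §3.1. Moves

**3.1.1.** Let $S$ be a finite subset of $\Gamma$, and let $U$ be small enough. For $\gamma\in S$, choose a smooth loop with monodromy $\gamma$, and a frame along it which closes up. The exponential map then gives a family of loops $U\times[0,1]\to B$. This family is the identity of $U$ at times 0 and 1, and an embedding of $U$ at every time.

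Lifting these loops defines, almost everywhere, a measure-preserving map $\sigma_\gamma$ of $\pi^{-1}(U)$ over $U$. Integrating $\nabla s=\alpha+\bar\alpha$ along the lifts gives
$$
x(\sigma_\gamma P)=\gamma x(P)+e_\gamma(P),\qquad e_\gamma(P)\in\mathbf R^{2g},\qquad \mathbf E|e_\gamma|\lesssim\varepsilon .
$$

For a word $\omega=\gamma_1\cdots\gamma_j$ in $S$, put $\sigma_\omega=\sigma_{\gamma_1}\circ\dots\circ\sigma_{\gamma_j}$. This map depends on the word, and not only on its value in $\Gamma$. We have
$$
x(\sigma_\omega P)=\omega x(P)+\sum_i\gamma_1\cdots\gamma_{i-1}\,e_{\gamma_i}(\sigma_{\gamma_{i+1}\cdots\gamma_j}P). \tag{1}
$$

**3.1.2.** We use one more move, the *slide*. Choose $t\in U$ uniformly at random, and lift the segment from $\pi(P)$ to $t$, starting at $P$. The slide sends $P$ to the end point of this lift. For fixed generic $t'$ and $t$, it is a bijection from $\pi^{-1}(t')$ to $\pi^{-1}(t)$.

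### §3.2. Almost invariant partitions

**Proposition 3.2.1.** *For every $R>0$ there is a finite partition of $\pi^{-1}(U)$ into sets of $\mu$-measure at most $R$ with the following property. For each $\sigma_\gamma$ $(\gamma\in S)$, and for the slide, the probability that a point and its image lie in different sets is $O(\sqrt{G/R})$.*

*Proof.* Let $f:C\to\mathbf P^1=S^2$ have degree $G$. Its Dirichlet energy is a constant times $G$. For any one of our moves $\sigma$, the Cauchy–Schwarz inequality along the paths gives
$$
\int\operatorname{dist}\bigl(f(P),f(\sigma P)\bigr)^2\,d\mu(P)\lesssim G. \tag{1}
$$
For the slide we also average over $t$. To bound the Jacobians in that case, we fix the end point on the first half of the segment and the starting point on the second half. The bound (1) remains true, with the same constant, after composing $f$ with any Möbius transformation.

Let $A\subset\pi^{-1}(U)$ have positive measure. The measure $f_*(\mu|_A)$ has no atoms. By Hersch's lemma [He70], we may apply a Möbius transformation so that its barycentre is the centre of the sphere.

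Cut the sphere along a random great circle. Two points at angle $\phi$ are separated with probability $\phi/\pi\ge(1-\cos\phi)/\pi$. So two independent random points of $A$ are separated with probability at least $1/\pi$. It follows that, with probability at least $1/4$, each side contains at least a tenth of $A$.

By (1), the expected measure of the points of $A$ which are separated from their image under some move is $O(\sqrt{G\mu(A)})$. By Markov's inequality, some cut satisfies both this bound and the balance condition.

Start from $\pi^{-1}(U)$ and cut repeatedly in this way, until every piece has measure at most $R$. The measures of the successive pieces containing a given point decrease by a factor at most $9/10$. Summing over the pieces $A$ which are cut, we get
$$
\sum_A\sqrt{G\mu(A)}=\int\sum_{A\ni P}\sqrt{G/\mu(A)}\;d\mu(P)\lesssim D\sqrt{G/R}.\qquad\square
$$

### §3.3. Short words

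**3.3.1.** Choose a symplectic basis and write
$$
x=(x',x'',x''')\in\mathbf R^2\times\mathbf R^{2g-4}\times\mathbf R^2 .
$$
Here the coordinates $x'''$ are dual to $x'$, and $x''$ consists of the remaining symplectic pairs. Consider the symplectic matrices
$$
u(v,M):\ (x',x'',x''')\mapsto(x',\ x''+vx',\ x'''+v^\dagger x''+Mx').
$$
The matrix $v$ has two columns $v_1,v_2$. With a suitable sign convention, the rows of $v^\dagger$ are $\langle v_i,\cdot\rangle$, and $M-\frac12v^\dagger v$ is symmetric.

Put $u(v)=u(v,\frac12v^\dagger v)$. It lies in $\Gamma$ if $v\equiv0\pmod{2\ell}$. The commutator of $u(v,M)$ and $u(\tilde v,\tilde M)$ is
$$
u\bigl(0,\ (\langle v_i,\tilde v_j\rangle+\langle v_j,\tilde v_i\rangle)_{i,j}\bigr). \tag{1}
$$

Let $h\in\Gamma$ fix $x'$ and $x'''$, and act on each symplectic pair in $x''$ by the same positive power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $\lambda>1$ be its largest eigenvalue. Put $\ell'=8\ell^2$.

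**Lemma 3.3.2.** *There is a finite set $S\subset\Gamma$, whose elements preserve the coordinates $x'$, such that the following holds for every integer $V\ge2$.*

*(i) If $v\equiv0\pmod{2\ell}$ and $|v|\lesssim V$, then some $u(v,M)$ is represented by a word of length $O(\log V)$. Each initial segment of this word has the form $u(v^*,M^*)h^j$, with $|v^*|,|h^j|\lesssim V$ and $|M^*|\lesssim V^2$.*

*(ii) For $m\in\{1,\dots,V\}^2$, some $u(0,M)$ such that the first row of $M$ is $\ell'm$ is represented by a word of length $O(\log V)$. All initial segments of this word have norm $O(V)$.*

*Proof.* (i) Write $v=v_++v_-$ according to the eigenvalues $\lambda^{\pm1}$ of $h$. Choose $n$ with $\lambda^n\asymp V$. Let $\xi_j$ be a nearest point to $h^{-j}v_+$ in the lattice of matrices divisible by $2\ell$. Then $\xi_j-h\xi_{j+1}$ and $\xi_n$ are bounded, and
$$
\xi_0=\sum_{0\le j<n}h^j(\xi_j-h\xi_{j+1})+h^n\xi_n .
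$$
Treat $v_-$ in the same way with $h^{-1}$. We obtain $v=\sum_{|j|\le n}h^jv^{(j)}$, where the $v^{(j)}$ are bounded and divisible by $2\ell$. The word
$$
h^{-n}\,u(v^{(-n)})\,h\,u(v^{(1-n)})\,h\cdots h\,u(v^{(n)})\,h^{-n}=\prod_ju(h^jv^{(j)})
$$
has the required properties, because $\sum_j|h^jv^{(j)}|\lesssim V$. We take $S$ to be closed under inverses. The inverse word then satisfies the same bounds.

(ii) Write $m=j\,m_1+m_0$ with $j=\lceil\sqrt V\rceil$ and $m_0,m_1\in\mathbf Z^2$ of size $O(\sqrt V)$. Let $e,f$ be a symplectic pair in the middle block, which exists since $g\ge3$. For $v=(2\ell j e,0)$ and $\tilde v=(2\ell i_1f,4\ell i_2f)$, the first row in 3.3.1 (1) is $\ell'j(i_1,i_2)$. So two commutators suffice.

Represent their factors by (i), with $\lceil\sqrt V\rceil$ in place of $V$. Every initial segment is then $u(v^*,M^*)h^i$ with $|v^*|,|h^i|\lesssim\sqrt V$ and $|M^*|\lesssim V$. Such a matrix has norm $O(V)$. $\square$

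## §4. Proofs of the main results

Let $Q$ be a large integer, and let $\hat h(\nu)\le\varepsilon^2$. Put
$$
V=3Q,\qquad L=\log Q,\qquad \delta=QL^2\varepsilon .
$$
In §4.1 and §4.2 we assume that $Q\delta$ is sufficiently small and that
$$
G\le Q^{2g-3}L^{-5}. \tag{$*$}
$$

### §4.1. Rational approximation of two coordinates

**4.1.1.** Call $b\in\mathbf T^2$ *spread* if each arc of length $2\delta$ in $\mathbf R/\mathbf Z$ contains $m\cdot b$ for at most $V^2/Q$ values of $m\in\{1,\dots,V\}^2$.

**Lemma 4.1.2.** *If $b$ is not spread, there is an integer $1\le n\lesssim Q$ with $\|nb\|\lesssim\delta$.*

*Proof.* We use the following standard fact. If the lattice points of a symmetric convex body span the ambient space, their number is $O(\text{volume}/\text{covolume})$.

Lift $b$ to $\mathbf R^2$. Taking differences, we find more than $V^2/Q=3V$ points $m\in\mathbf Z^2\cap[-V,V]^2$, and integers $j(m)$, such that $|m\cdot b-j(m)|\le2\delta$. These $m$ span $\mathbf R^2$, since a line contains at most $2V+1$ of them.

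The points $(m,j(m))$ do not span $\mathbf R^3$. Otherwise their number would be $O(V^2\delta)$, which is impossible when $Q\delta$ is small. Hence $j(m)=m\cdot a/n$, with $a\in\mathbf Z^2$, $n\ge1$ and $\gcd(a_1,a_2,n)=1$.

The points $m$ thus lie in a sublattice of index $n$. They also lie in the body defined by $m\in[-V,V]^2$ and $|m\cdot(b-a/n)|\le2\delta$. Therefore
$$
\frac{V^2}Q\lesssim\frac1n\min\Bigl(V^2,\ \frac{V\delta}{|b-a/n|}\Bigr).
$$
This gives both assertions. $\square$

**Proposition 4.1.3.** *Let $\xi,\xi'$ be integral linear forms on $\mathbf Z^{2g}$ which are orthogonal for the symplectic form, and let $U$ be small enough. With probability $1-O(1/L)$, there is an integer $1\le n\lesssim Q$, depending on the point, such that*
$$
\|n\,\xi(x)\|,\ \|n\,\xi'(x)\|\lesssim\delta .
$$

*Proof.* The two forms lie in a saturated isotropic sublattice of rank 2. Since $\Gamma(\ell)$ is normal in $\operatorname{Sp}_{2g}(\mathbf Z)$, we may assume that they are integral combinations of the coordinates $x'$ of 3.3.1. Put $b(P)=\ell'x'(P)$. By Lemma 4.1.2, it suffices to show that $b(P)$ is spread with probability $O(1/L)$.

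Choose $P$ at random, and independently choose $m_1,\dots,m_{2g-3}$ uniformly in $\{1,\dots,V\}^2$. Let $\omega_1$ be the word of 3.3.2 (i) for the matrix $v$ with rows $\ell'm_1,\dots,\ell'm_{2g-4}$. Let $\omega_2$ be the word of 3.3.2 (ii) for $m_{2g-3}$. Put
$$
P_1=\sigma_{\omega_1}P,\qquad P_2=\sigma_{\omega_2}P_1,
$$
and let $P_3$ be a slide of $P_2$.

We apply 3.1.1 (1). For $\omega_1$, the expected error is $O(L\varepsilon)$ in $x'$ and $O(QL\varepsilon)$ in $x''$. For $\omega_2$, it is $O(QL\varepsilon)$ in all coordinates. So the following event $\mathcal E$ has probability $1-O(1/L)$:
$$
\|x''_j(P_2)-x''_j(P)-m_j\cdot b(P)\|\le\delta\qquad(1\le j\le2g-4),
$$
$$
\|x'''_1(P_2)-x'''_1(P_1)-m_{2g-3}\cdot b(P)\|\le\delta .
$$

Fix $P$ with $b(P)$ spread, and fix a point $P^*$. If $\mathcal E$ holds and $P_2=P^*$, then each of $m_1,\dots,m_{2g-4}$ lies in a set of proportion at most $1/Q$. These choices determine $P_1$, and then $m_{2g-3}$ also lies in a set of proportion at most $1/Q$. Thus, given $P$, the probability that $\mathcal E$ holds and $P_2=P^*$ is at most $Q^{3-2g}$.

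Take the partition of 3.2.1 with $R=Q^{2g-3}/L$, and let $A$ be the piece containing $P$. Sum over the points of $A$ above $t$, and integrate over $t\in U$. Since the slide is a bijection between fibres, we get
$$
\mathbf P\bigl(b(P)\text{ is spread},\ \mathcal E,\ P_3\in A\bigr)\le RQ^{3-2g}=1/L .
$$
On the other hand, $P_3$ is reached from $P$ by $O(L)$ moves, each applied to a uniformly distributed point. By 3.2.1 and $(*)$,
$$
\mathbf P(P_3\notin A)\lesssim L\sqrt{G/R}\le1/L .
$$
The assertion follows. $\square$

### §4.2. Approximation by torsion points

**Proposition 4.2.1.** *Let $\eta>0$, and let $U$ be small enough in terms of $\eta$. If $Q$ is large, then with probability at least $1/2$ there is an integer $1\le n\le Q^{1+\eta}$ such that $\|nx\|\le Q^\eta\delta$.*

*Proof.* Let $e_1,\dots,e_g,f_1,\dots,f_g$ be a symplectic basis of linear forms, and let $M$ be a large integer. The quadric $\sum a_jb_j=0$ is irreducible, is not contained in a hyperplane, and has dense rational points. So we can choose $M$ integral forms
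$$
\xi_i=\sum_ja_{ij}e_j+\sum_jb_{ij}f_j,\qquad \sum_ja_{ij}b_{ij}=0,
$$
any $2g$ of which are linearly independent.

Each $\xi_i$ is obtained from the forms $\pm e_j,\pm f_j$ by finitely many additions of two orthogonal forms. Apply 4.1.3 to all the pairs which occur, and to the pairs $(e_j,e_j)$ and $(f_j,f_j)$. With probability $1-O(1/L)$, its conclusion holds for all of them. Fix such a point.

For each form $\xi$ which occurs, let $t(\xi)\in\mathbf Q/\mathbf Z$ be a fraction $a/n$ with $n\lesssim Q$ and $\|\xi(x)-a/n\|\lesssim\delta/n$. It is unique. Indeed, suitable lifts of two such fractions satisfy $|an'-a'n|\lesssim Q\delta$, and hence $an'=a'n$. By uniqueness, $t$ is additive on each of our pairs.

Consequently there is a torsion point $T\in\mathbf T^{2g}$ with $t(\xi_i)=\xi_i(T)$ for all $i$. Let $n$ be the order of $T$, and let $n/n_i$ be the order of $\xi_i(T)$. Then
$$
n/n_i\lesssim Q,\qquad \|\xi_i(nx)\|\lesssim n_i\delta . \tag{1}
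$$

Let $d$ be the product of the absolute values of all determinants formed from $2g$ of the $\xi_i$. The greatest common divisor of any $2g$ of the $n_i$ divides $d$. Considering one prime at a time, we get
$$
\prod_in_i\le d^Mn^{2g-1}.
$$
Hence the $2g$ smallest $n_i$ are $O(n^{2g/(M-2g)})$.

For $M$ large in terms of $\eta$, (1) now shows that these $n_i$ are $O(Q^{\eta/2})$ and that $n\lesssim Q^{1+\eta/2}$. Cramer's rule for the corresponding forms gives $\|dnx\|\lesssim Q^{\eta/2}\delta$. The integer $dn$ has the required properties. $\square$

### §4.3. End of the proofs

**4.3.1.** *Proof of Theorem 1.2.2.* The condition $(1+\beta)c_k<1$ is equivalent to $3+1/\beta>a_k$. Choose $\beta$ and $a$ with
$$
a_k<3+1/\beta<a<\kappa(2g-3).
$$
Then choose a small $\eta>0$, and a disc $U$ as in 4.2.1.

Let $\nu$ be non-torsion with $\hat h(\nu)\le\varepsilon^2$, where $\varepsilon>0$ is small. Put $Q=\lceil\varepsilon^{-2/a}\rceil$. As $a>4$, the product $Q\delta$ tends to 0 with $\varepsilon$.

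Suppose that $(*)$ holds. Put $r=(Q\varepsilon)^{1/(1+\beta)}$. Since $Q\varepsilon\asymp Q^{1-a/2}$, we have $Q^\eta\delta\le r$ when $\eta$ and $\varepsilon$ are small. None of the normal functions $n\nu$ $(n\ge1)$ is zero. So Propositions 4.2.1 and 2.1.1 give
$$
\frac12\le\sum_{n\le Q^{1+\eta}}\mathbf P(\|nx\|\le r)
\lesssim Q^{1+\eta}\bigl(r^{2\beta}+Q^{2+2\eta}\varepsilon^2r^{-2}\bigr)
\lesssim Q^{\,1+3\eta-(a-2)\beta/(1+\beta)} .
$$
We have $(a-2)\beta>1+\beta$. Thus the last exponent is negative for small $\eta$, which is a contradiction for small $\varepsilon$.

Hence $(*)$ fails. For all $\varepsilon$ below a threshold depending only on $H$ and $\kappa$, we conclude that
$$
\operatorname{gon}(C)>Q^{2g-3}L^{-5}\ge\varepsilon^{-2/\kappa}.
$$
This proves the theorem. $\square$

**4.3.2.** *Proof of Corollary 1.2.3.* Let $H$ be the middle cohomology of the smooth members of the pencil, twisted to have weight $-1$. Its monodromy group is that of the universal family, by the Zariski–Lefschetz theorem. By Beauville [Bea86], in odd dimension this is either the full symplectic group or the stabilizer of a quadratic form modulo 2. So 1.2.1 (1) holds.

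By the Picard–Lefschetz formula, $N^2=0$ and $\operatorname{Im}N$ is a line, so 1.2.1 (2) holds. Taking the closure of $Z$ defines $\nu_Z$ over all smooth members.

The level is at most $n$, and
$$
2g=\frac{(e-1)^{n+2}-(e-1)}e\ \ge\ \frac{2^{n+2}-2}3 .
$$
If $n=3$ and $e=3$, then $k=1$ and $2g=10$. If $n=3$ and $e\ge4$, then $a_k<8$ and $2g\ge60$. If $n\ge5$, then $a_k\le2+(n+2)^2/4<2g-3$. In every case $a_k/(2g-3)<1$. Since $\operatorname{gon}(C)\le D$, the corollary follows from Theorem 1.2.2. $\square$

## §5. Examples and complements

**5.1.** *Examples.* For a Lefschetz pencil of quintic threefolds, $k=3$ and $2g=204$. Since $(5+\sqrt5)/201<1/27$, every homologically trivial one-cycle over $\mathbf C(C)$ with non-torsion normal function satisfies
$$
\hat h(\nu_Z)\ge c\,\operatorname{gon}(C)^{-1/27}.
$$
For a general pencil such cycles exist, by Griffiths' theorem on differences of lines [G69].

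For cubic and quartic threefolds, one can take any exponent greater than $4/7$ and $4/57$, respectively. For a polarized abelian scheme of relative dimension $g\ge3$ satisfying 1.2.1 (1), one can take any exponent greater than $4/(2g-3)$.

**5.2.** *What is not proved.* Suppose that $H$ has a non-torsion normal function $\nu_0$ of finite height on some curve $C_0$. A solution of $n\nu=\nu_0$ is defined on a cover of $C_0$ of degree at most $n^{2g}$, and has height $n^{-2}\hat h(\nu_0)$. So the exponent in Theorem 1.2.2 cannot be smaller than $1/g$.

For fixed level, our exponent therefore has the correct order of magnitude in $g$, but we do not determine the best constant. The argument also does not remove either condition of 1.2.1. Condition (1) supplies the words of §3.3, and condition (2) supplies the coordinates of §2.3.
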